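\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\varepsilon}

\title[Uniqueness of the blow-up for $\mathbb Z/2$ harmonic spinors]
{Uniqueness of the blow-up for $\mathbb Z/2$ harmonic spinors and two-valued Dirichlet minimizers in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
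\begin{abstract}
We prove that a $\mathbb Z/2$ harmonic spinor or $1$-form on a Riemannian three-manifold has a unique blow-up at every point of its zero set, as Taubes expected. The same holds at every singular point of a two-valued Dirichlet minimizer of three variables, in any codimension. In both cases the solution is asymptotic to a nonzero homogeneous one, and the possible degrees form a discrete set. Nothing is assumed about the blow-up.

The proof rests on an epiperimetric inequality, obtained from a Lyapunov--Schmidt reduction restricted to traces with boundedly many branch points. The reduced functional remains definable in an o-minimal structure when branch points collide. The other branch points are removed by a compactness argument.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A monotonicity formula produces homogeneous blow-ups only along subsequences, and a first-order description of a singularity requires that they all coincide. Simon \cite{Sim} proved this for a large class of analytic problems, when the link of one blow-up is smooth. There is no comparable theorem for singular links. Recently, Carducci and Tortone \cite{CT} treated some cones with singular link in the Alt--Phillips problem, by combining a constructive and an indirect approach to epiperimetric inequalities.

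Here we also use an epiperimetric inequality, for maps with values in
\[
\X:=\R^n/\{\pm1\},
\]
and we obtain uniqueness at all points in dimension three. Such maps arise in two settings.

\smallskip
Let $M$ be a connected smooth Riemannian three-manifold, and let $V$ be a Clifford module bundle of real rank $n$, with compatible metric and connection and with Dirac operator $D$. A \emph{$\mathbb Z/2$ harmonic spinor} consists of a closed set $Z\subsetneq M$, a Euclidean real line bundle $\I$ over $M\setminus Z$, and a nowhere vanishing section $\psi$ of $V\otimes\I$ with $D\psi=0$. One requires that, after extension by zero to $M$, $|\psi|$ is locally H\"older continuous and $|\nabla\psi|\in L^2_{\rm loc}(M)$. The choice $D=d+d^*$ includes the \emph{$\mathbb Z/2$ harmonic $1$-forms}.

These objects describe the loss of compactness for flat $\mathrm{PSL}(2,\C)$ connections \cite{T1} and for the Seiberg--Witten equations with several spinors \cite{HW}. Taubes \cite{T2} showed that they have homogeneous blow-ups and that $Z$ has codimension at least two, and Zhang \cite{Zha} proved that $Z$ is rectifiable. Blow-ups can branch along many rays and are not classified; see \cite{TW1,CH1,CH2} for examples.

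The uniqueness of tangent cones at all points was asserted in \cite[Lemma 8.8]{T1}, but the proof contained an error. In the introduction of \cite{T2}, Taubes reports the error and remarks that the statement is likely to be true. He proves it at points near which the frequency is constant along $Z$.

\smallskip
The second setting is Almgren's theory of multi-valued Dirichlet minimizers \cite{Alm}, the linear model for branching of area-minimizing currents. A two-valued minimizer has the form $g\pm u$, with $g$ harmonic and $u$ an $\X$-valued minimizer. If $u\not\equiv0$, the singular points are the zeros of $u$. For planar domains, uniqueness of blow-ups was proved by De Lellis and Spadaro \cite{DS1}, following Chang. In higher dimensions the singular set is rectifiable \cite{KW,DMSV}, and Krummel and Wickramasekera \cite{KW} proved uniqueness outside a set which is null for the Hausdorff measure of codimension two. That result concerns blow-ups depending on two variables. As far as we know, uniqueness at all points was open in both settings.

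\subsection{Uniqueness of the blow-up}
In normal coordinates at $p\in M$ and in a smooth orthonormal frame of $V$, a $\mathbb Z/2$ harmonic spinor is a continuous map from a ball of $\R^3$ to $\X$.

\begin{theorem}\label{t:spinor}
Let $(Z,\I,\psi)$ be a $\mathbb Z/2$ harmonic spinor on a three-manifold, and let $p\in Z$. There are $\alpha>0$ and an $\alpha$-homogeneous $\mathbb Z/2$ harmonic spinor $b\not\equiv0$ on $\R^3$ such that
\[
r^{-\alpha}\psi(r\,\cdot)\to b\quad\text{locally uniformly as }r\to0^+.
\]
\end{theorem}

\begin{theorem}\label{t:dir}
Let $g\pm u$ be a two-valued Dirichlet minimizer on an open subset of $\R^3$, and let $x_0$ be a singular point. There are $\alpha>0$ and an $\alpha$-homogeneous minimizer $b\not\equiv0$ such that $r^{-\alpha}u(x_0+r\,\cdot)\to b$ locally uniformly as $r\to0^+$.
\end{theorem}

Both theorems follow from a statement about almost minimizers. Set
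\[
H_u(x,r):=\frac1{r^2}\int_{\partial B_r(x)}|u|^2,\qquad
N_u(x,r):=\frac1{rH_u(x,r)}\int_{B_r(x)}|\nabla u|^2,
\]
with $N_u:=+\infty$ where $H_u=0$.

\begin{condition}\label{cond}
The map $u\in W^{1,2}(B_1;\X)$, with $B_1\subset\R^3$, has the following properties.
\begin{itemize}
\item[(i)] There is $\Lambda\ge0$ such that, for every ball $B\Subset B_1$ and every $h\in W^{1,2}(B;\X)$ with $h=u$ on $\partial B$,
\[
\int_B|\nabla u|^2\le\int_B|\nabla h|^2+\Lambda\int_B\big(|x||\nabla u|^2+|u|^2\big).
\]
\item[(ii)] $\liminf_{r\to0^+}N_u(0,r)<+\infty$.
\end{itemize}
\end{condition}

Such maps are continuous near the origin, by Lemma \ref{l:compact}.

\begin{theorem}\label{t:main}
If $u$ satisfies Condition \ref{cond} and $u(0)=0$, then $N_u(0,r)$ tends to some $\alpha>0$, and $r^{-\alpha}u(r\,\cdot)$ converges locally uniformly to an $\alpha$-homogeneous minimizer $b\not\equiv0$.
\end{theorem}

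\subsection{Zero sets and frequencies}
The first consequence concerns the shape of the zero set.

\begin{corollary}\label{c:zero}
In each of the theorems above, $\{b=0\}$ consists of the origin and finitely many rays. For every $\eps>0$, all other zeros of the solution sufficiently close to the base point lie within angle $\eps$ of these rays. If $b$ changes sign around one of the rays, then every sufficiently small sphere about the base point contains a zero within angle $\eps$ of that ray.
\end{corollary}

The method also gives a gap on both sides of every frequency.

\begin{theorem}\label{t:discrete}
For each $n$, the set of degrees of nonzero homogeneous minimizers $\R^3\to\X$ has no finite accumulation point.
\end{theorem}

\subsection{Strategy of the proof: the epiperimetric inequality}
Fix $\alpha>0$, write $\Sp:=\partial B_1$, and consider the Weiss energy
\[
W(h):=\int_{B_1}|\nabla h|^2-\alpha\int_\Sp|h|^2 .
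\]
For a finite set $a\subset\Sp$ of even cardinality, let $\I_a$ be the flat Euclidean line bundle over $\Sp\setminus a$ with holonomy $-1$ around each point of $a$. Let $\HH_a$ be the space of sections $v$ of $\I_a\otimes\R^n$ with $v,\nabla v\in L^2$. Each of them defines a map in $W^{1,2}(\Sp;\X)$. We denote by $\V_m$ the set of maps obtained in this way with $\#a\le m$.

An \emph{admissible modulus} is a nondecreasing function $\omega:(0,\infty)\to(0,1]$ such that $\int_0^1ds/\omega(s)<\infty$. Logarithmic epiperimetric inequalities correspond to $\omega(s)=c\,s^\theta$ near $0$, with $\theta<1$.

\begin{theorem}\label{t:epi}
Given $\alpha$, $m$ and $n$, there is an admissible modulus $\omega$ with the following property. Let $c\in\V_m$ with $\|c\|_{L^2}\le1$, let $z$ be its $\alpha$-homogeneous extension, and suppose that $W(z)\le E$ for some $E\in(0,1]$. Then there is $h\in W^{1,2}(B_1;\X)$, with $h=c$ on $\Sp$, such that
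\[
W(h)\le E-\omega(E)^2 .
\]
\end{theorem}

As in \cite[Section 8]{CT}, the work is divided in two. A Lyapunov--Schmidt reduction is performed only on a class of traces with controlled singular structure, where a \L ojasiewicz inequality is available and a gradient flow gives a competitor. The part of the trace which lacks this structure is handled by an indirect argument. In \cite{CT} the class consists of the functions invariant along the spine, and the reduced functional is analytic. In our setting both halves need new arguments.

\subsubsection{The constructive part}
Our class is $\V_m$. The branch points must be free to move and to collide, because a zero of the blow-up may split into several branch points. The energy is not analytic at collisions. We show that it is nevertheless a quotient of analytic functions of the relative positions and of $\sqrt t$, $t\log t$ and $1/\log t$, where $t$ runs over the ratios of consecutive scales. Hence Kurdyka's form \cite{Kur} of the \L ojasiewicz inequality applies. In the coordinates $-1/\log t$, the gradient of the reduced functional is controlled by the $L^2$ slope of the energy.

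The dependence of eigenvalues on branch points was studied in \cite{BNNT,TW2,CH1}, and definability for planar Dirichlet problems in \cite{Kai}. Our coordinates are modelled on those of Fulton and MacPherson \cite{FM}. The passage from a \L ojasiewicz inequality to an epiperimetric inequality through a constrained flow goes back to \cite{CSV}. Since $\V_m$ has no linear structure, we implement it with minimizing movements \cite{AGS}.

\subsubsection{The indirect part}
The trace of a solution need not belong to $\V_m$. We show that, on well-chosen spheres, its zeros are covered by a bounded number of discs on which the solution is no larger than its deviation from homogeneity. Otherwise a rescaling converges to a minimizer of two variables, and the frequency drops by at least $1/2$. Cutting the trace off on these discs gives an element of $\V_m$, at a cost controlled by the monotonicity formula.

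\subsubsection{Extra comments}
We do not show that $\omega$ is a power, and we claim no explicit rate of convergence. We also do not treat domains of dimension four or more, or $Q$-valued minimizers with $Q\ge3$. The reduction uses that the link is a surface, and the covering argument uses that every branch point is a zero.

\subsection{Structure of the paper}
Section \ref{s:prelim} contains the background. We construct the reduced functional in Section \ref{s:red} and prove the \L ojasiewicz inequality in Section \ref{s:loj}. Theorem \ref{t:epi} is proved in Section \ref{s:epi}, the covering result in Section \ref{s:cover}, and the remaining statements in Section \ref{s:final}.

\section{Preliminaries}\label{s:prelim}
\subsection{Notations and conventions}
We write $\dd(p,q):=\min|p\pm q|$ for the distance of $\X$, $\dd_2$ for the induced $L^2$ distance between maps, and $\|\cdot\|_p$ for the norm of $L^p(\Sp)$. Sobolev maps are understood as in \cite{DS1}. Expressions which are even in $(u,\nabla u)$ are well defined almost everywhere. There are a bi-Lipschitz embedding $\iota$ of $\X$ in a Euclidean space and a Lipschitz left inverse $\varpi$ defined on that whole space \cite[Theorem 2.1]{DS1}.

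The class of admissible moduli contains $\min\{1,\sqrt s\}$. It is closed under minima and under $\omega\mapsto c\,\omega(c'\,\cdot)$, for $c\in(0,1]$ and $c'>0$. We set $\omega(0):=0$, and we note that
\begin{equation}\label{e:small}
\frac s{\omega(s)}\le\int_0^s\frac{ds'}{\omega(s')}\to0\quad\text{as }s\to0^+.
\end{equation}

\subsection{Minimizers and blow-ups}
A \emph{minimizer} is an $\X$-valued local minimizer of the Dirichlet energy. The following facts are due to Almgren; see \cite[Chapter 3]{DS1}. Let $b\not\equiv0$ be a minimizer on a connected open subset of $\R^3$.
\begin{itemize}
\item[(M1)] If $b$ is minimizing in $B_1$, then $\int_{B_s}|\nabla b|^2\le Cs^{1+2\gamma}\int_{B_1}|\nabla b|^2$ for $s<1$, where $C,\gamma>0$ depend only on $n$.
\item[(M2)] $H_b>0$ and $r\partial_r\log H_b=2N_b$. The function $N_b(x,\cdot)$ is nondecreasing, and it is constant only if $b$ is homogeneous about $x$. The \emph{order} $N_b(x,0^+)$ is positive if $b(x)=0$.
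\item[(M3)] Normalized rescalings at $x$ subconverge locally uniformly to nonzero minimizers, homogeneous of degree $N_b(x,0^+)$. If $b$ is homogeneous and $x\ne0$, these limits are invariant in the direction $x$.
\item[(M4)] The set $\{b=0\}$ has Hausdorff dimension at most one.
\end{itemize}
If $b$ is defined on $\R^3$, the growth exponent $N_b(\infty):=\lim_{r\to\infty}N_b(x,r)$ does not depend on $x$. If it is finite, then (M2) and compactness give nonzero blow-downs, which are minimizers homogeneous of degree $N_b(\infty)$.

By (M2), $H_b(0,r)$ is a log-convex function of $\log r$, and hence so is $\fint_{B_r}|b|^2$. Therefore
\begin{equation}\label{e:doubling}
r\mapsto \fint_{B_{2r}}|b|^2\Big/\fint_{B_r}|b|^2\quad\text{is nondecreasing.}
\end{equation}
This ratio tends to $4^{N_b(0,0^+)}$ as $r\to0$ and, for global $b$, to $4^{N_b(\infty)}$ as $r\to\infty$.

\begin{lemma}\label{l:planar}
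Let $b\not\equiv0$ be a minimizer on $\R^3$.
\begin{itemize}
\item[(i)] If $b$ is homogeneous, it has finitely many zeros on $\Sp$.
\item[(ii)] If $b$ is invariant in a direction $e$ and $N_b(\infty)<\infty$, then $N_b(\infty)\in\frac12\N_0$ and the zeros of $b$ in $e^\perp$ are isolated. If there are at least two of them, each has order at most $N_b(\infty)-\frac12$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider first a nonzero homogeneous minimizer which is invariant in one direction. It has no zeros off its axis, since otherwise it would vanish on a half-plane, against (M4). It therefore equals $r^\nu\phi(\vartheta)$ in cylindrical coordinates, where $\phi$ is $4\pi$-periodic and $\phi''=-\nu^2\phi$. Thus $\nu\in\frac12\N_0$.

This applies to the blow-ups at points of $\Sp$ in (i), and to all blow-ups and blow-downs in (ii). An accumulation of zeros in $\Sp$, respectively in $e^\perp$, would produce a blow-up with a zero off its axis. Finally, if a zero in (ii) has order $N_b(\infty)$, then $b$ is homogeneous about it, and so has no other zero in $e^\perp$.
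\end{proof}

\subsection{Almost minimizers}
We call $u$ an \emph{$\eta$-minimizer} if, for all balls $B$ compactly contained in its domain and all $h$ with $h=u$ on $\partial B$,
\[
\int_B|\nabla u|^2\le\int_B|\nabla h|^2+\eta\int_B\big(|\nabla u|^2+|u|^2\big).
\]
The maps $\mu\,u(x+s\,\cdot)$, with $\mu>0$ and $s\le1$, are then $\eta$-minimizers too. The next lemma is a routine extension of the theory in \cite{DS1}.

\begin{lemma}\label{l:compact}
There are $\eta_0,\gamma'>0$ such that every $\eta_0$-minimizer in $B_1$ satisfies
\[
\|u\|_{C^{0,\gamma'}(B_s)}+\|\nabla u\|_{L^2(B_s)}\le C(s)\|u\|_{L^2(B_1)}\quad\text{for }s<1.
\]
If $\eta_k\to0$, any sequence of $\eta_k$-minimizers which is bounded in $L^2(B_1)$ subconverges locally uniformly to a minimizer.
\end{lemma}
\begin{proof}
The gradient bound follows by comparison with $(1-\chi)u$, for cut-off functions $\chi$, and hole filling.

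Next, let $u_k$ have bounded energy and be minimizing in all balls up to additive errors tending to zero. By \cite[Lemma 3.2]{DS2}, along a subsequence, either $u_k\to u$ in $L^2$, or $\dd_2(u_k,p_k+u)\to0$ with $u$ single-valued and $p_k\in\R^n$ divergent. In both cases the energy is lower semicontinuous on open sets. Set $p_k:=0$ in the first case.

Let $h$ agree with $u$ outside $B_s$, and let $s<s'<1$. Along a subsequence, we can find a shell in $B_{s'}\setminus B_s$ where $u_k$ and $h$ have arbitrarily small energy. We join $p_k+h$ to $u_k$ across it by
\[
\varpi\big(\chi\,\iota(p_k+h)+(1-\chi)\,\iota(u_k)\big).
\]
The term containing $\nabla\chi$ tends to zero in $L^2$. Letting $s'\downarrow s$, we get $\limsup_k\int_{B_s}|\nabla u_k|^2\le\int_{B_s}|\nabla h|^2$. Hence $u$ is a minimizer, or is harmonic, and the energies converge locally.

Now set $\Phi(s):=s^{-1}\int_{B_s(x)}(|\nabla u|^2+|u|^2)$. By the previous step and (M1), for each small $\theta$ there is $\eta_0$ such that $\eta_0$-minimizers satisfy $(\theta s)^{-1}\int_{B_{\theta s}(x)}|\nabla u|^2\le\frac14\Phi(s)$. The Poincar\'e inequality for $|u|$ gives $(\theta s)^{-1}\int_{B_{\theta s}(x)}|u|^2\le C(\theta^2+s^2/\theta)\Phi(s)$. Thus $\Phi(\theta s)\le\frac12\Phi(s)$ for a fixed $\theta$ and all small $s$. Morrey's lemma yields the H\"older estimate, and the last assertion follows.
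\end{proof}

\subsection{The spherical energy}
Set $\lambda:=\alpha(\alpha+1)$ and $\F(v):=\int_\Sp(|\nabla v|^2-\lambda|v|^2)$. If $h(r\theta)=r^\alpha\phi_r(\theta)$, with $\phi_r$ bounded in $L^2(\Sp)$, an integration by parts in $r$ gives
\begin{equation}\label{e:slicing}
W(h)=\int_0^1r^{2\alpha}\F(\phi_r)\,dr+\int_0^1r^{2\alpha+2}\|\partial_r\phi_r\|_2^2\,dr.
\end{equation}

We identify $\Sp$ with $\C\cup\{\infty\}$ by stereographic projection. For a smooth vector field $X$ with flow $\Psi_\tau$, set $\delta_X\F(v):=\frac d{d\tau}\F(v\circ\Psi_\tau^{-1})|_{\tau=0}$. If $X$ has compact support in $\C$, conformal invariance gives
\begin{equation}\label{e:inner}
\delta_X\F(v)=\int_\C\Big(|\nabla v|^2\operatorname{div}X-2\sum_{i,j}\partial_iv\cdot\partial_jv\,\partial_iX_j\Big)+2\lambda\int_\Sp v\cdot\nabla_Xv .
\end{equation}
The first integrand vanishes wherever $X$ is holomorphic.

Points have zero capacity in $\Sp$. Hence sections vanishing near $a$ are dense in $\HH_a$, and Kato's inequality $-\Delta|v|\le|\Delta v|$ holds across $a$ when $v\in\HH_a$ and $\Delta v\in L^2$. Consequently
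\begin{equation}\label{e:sup}
\|v\|_\infty\le C\big(\|\Delta v\|_2+\|v\|_2\big),\quad\text{with $C$ independent of $a$.}
\end{equation}

\begin{lemma}\label{l:closed}
A sequence in $\V_m$ which is bounded in $W^{1,2}$ subconverges in $L^2$ to an element of $\V_m$, and $\F$ is lower semicontinuous along the subsequence.
\end{lemma}
\begin{proof}
Let $v_k\in\HH_{a_k}$. We may assume that the points of $a_k$ converge. Let $a'$ be the set of limits, and let $a\subset a'$ consist of those which attract an odd number of points. Outside any union of small discs about $a'$, we have $\I_{a_k}\cong\I_a$ for large $k$. A diagonal subsequence of $v_k$ then converges weakly, locally in $\Sp\setminus a'$, to a section of finite energy. The points of $a'\setminus a$ are removable, so the limit lies in $\HH_a$. The convergence is strong in $L^2(\Sp)$, by Rellich's theorem and the $L^4$ bound on $|v_k|$.
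\end{proof}

\subsection{Definable functions}
\emph{Definable} means definable in the structure $\R_{\rm an,exp}$, which is o-minimal \cite{DM}. This class contains $\exp$, $\log$, the semialgebraic functions and the restrictions of real-analytic functions to compact boxes. It is closed under algebraic operations and composition.

\begin{theorem}[{\cite[Theorem 1]{Kur}}]\label{t:kurdyka}
Let $G$ be a definable $C^1$ function on a bounded open subset of a Euclidean space. There are $s_0>0$ and an admissible modulus $\omega$ such that $|\nabla G|\ge\omega(|G|)$ wherever $0<|G|<s_0$.
\end{theorem}

Kurdyka's statement, applied on $\{G\ne0\}$, is that $|\nabla(\Psi\circ|G|)|\ge c>0$ for small $|G|$, with $\Psi$ positive, strictly increasing, $C^1$ and definable. Since $\Psi'$ is monotone and integrable near $0$, this gives the form above.

\section{A partial Lyapunov--Schmidt reduction}\label{s:red}
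In this section we reduce $\F$, restricted to $\V_m$, to a function of finitely many variables. The main result is Proposition \ref{p:definable}, which says that this function is definable up to collisions of branch points.

\subsection{Coordinates near a collision}
Let $\mathcal T$ be a finite tree with root $o$ and an even number of leaves; the root is not counted as a leaf. Denote by $\hat I$ the parent of a vertex $I\neq o$, and call $I$ \emph{inner} if it is neither the root nor a leaf. Given $\eps>0$, parameters $p_I\in\C$ for $I\ne o$, and parameters $t_I>0$ for inner $I$, define centers and scales by
\[
\zeta_o:=0,\quad\rho_o:=1,\qquad \zeta_I:=\zeta_{\hat I}+\rho_{\hat I}\,p_I,\qquad \rho_I:=\eps^2t_I\,\rho_{\hat I}.
\]
Set $a(p,t):=\{\zeta_I: I\text{ is a leaf}\}$. A \emph{base point} is a value $p^0$ of $p$ such that $p^0_I\ne p^0_J$ for distinct siblings $I,J$. We use the parameter set
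\[
\mathcal P:=\{(p,t):\ |p_I-p_I^0|<\delta,\ 0<t_I<\delta\}.
\]
For small $\delta$, distinct leaves give distinct points.

\subsection{The reduced functional}
Fix $\mathcal T$ and $p^0$, and let $\kappa>0$ be small. Choose disjoint closed geodesic discs $K_1,\dots,K_L$ of radius at most $\kappa$ which cover $\Sp$ up to area $\kappa^4$ and avoid the points $p_I^0$ with $\hat I=o$. For small $\delta$ they avoid $a(p,t)$.

Since $\mathcal P$ is contractible, the bundles $\I_{a(p,t)}$ are the restrictions of one flat line bundle over $\{(p,t,x):x\notin a(p,t)\}$. We trivialize it over each $\mathcal P\times K_j$. Any isotopy of $\Sp$ which follows $a(p,t)$ and fixes the discs $K_j$ pointwise lifts, by parallel transport, to bundle isomorphisms preserving these trivializations. For $v\in\HH_{a(p,t)}$ define $\Pi v\in\R^{nL}$ by
\[
(\Pi v)_j:=\Big(\frac{\lambda+1}{|K_j|}\Big)^{1/2}\int_{K_j}v .
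\]
The Poincar\'e inequality on each $K_j$, and the $L^4$ bound for $|v|$ on the rest of $\Sp$, give $(\lambda+1)\|v\|_2^2\le|\Pi v|^2+C\kappa^2\|v\|^2_{W^{1,2}}$. We fix $\kappa=\kappa(\lambda)$ so that
\begin{equation}\label{e:coercive}
\F(v)+|\Pi v|^2\ge\tfrac12\|v\|_{W^{1,2}}^2 .
\end{equation}
The \emph{reduced functional} is
\begin{equation}\label{e:G}
G(p,t,\xi):=\min\big\{\F(v)+|\Pi v-\xi|^2:\ v\in\HH_{a(p,t)}\big\},\qquad\xi\in\R^{nL}.
\end{equation}

\begin{proposition}\label{p:definable}
For every $\mathcal T$ and $p^0$ there is $\eps>0$ such that, for all small $\delta$, the function $G$ is real-analytic and definable on $\mathcal P\times\R^{nL}$.
\end{proposition}

\subsection{The energy of a neck}
On an annulus $\{r_1<|\zeta|<r_2\}$, the equation $\Delta v+\lambda v=0$ separates into
\begin{equation}\label{e:ode}
(r\partial_r)^2y-\nu^2y+U(r)y=0,\qquad U(r):=\frac{4\lambda r^2}{(1+r^2)^2}=\sum_{i\ge1}U_ir^{2i},
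\end{equation}
where $\nu\in\frac12\N_0$. Let $\mathsf N_\nu$ be the matrix which maps $(y(r_1),y(r_2))$ to $(-r_1y'(r_1),r_2y'(r_2))$ for every solution $y$.

\begin{lemma}\label{l:neck}
There are $R,\delta_0>0$ and matrix functions $F_\nu$, holomorphic and bounded uniformly in $\nu$ on the polydisc of radii $(R/2,\delta_0,\delta_0,\delta_0)$, such that
\[
\mathsf N_\nu=(1+\nu)\,F_\nu\big(r_2,\sqrt t,\ t\log t,\ 1/\log t\big)
\]
whenever $r_2<R/2$ and $t:=r_1/r_2$ is small.
\end{lemma}
\begin{proof}
The Frobenius method gives the solutions $r^\nu P$ and $r^{-\nu}Q+k\,r^\nu P\log r$, where $P=\sum P_jr^{2j}$, $Q=\sum Q_jr^{2j}$, $P_0=1$ and
\[
4j(j+\nu)P_j=-\sum_{i\ge1}U_iP_{j-i},\qquad
4j(j-\nu)Q_j+2(2j-\nu)kP_{j-\nu}=-\sum_{i\ge1}U_iQ_{j-i}.
\]
If $\nu\notin\N_0$, we take $k=0$ and $Q_0=1$. If $\nu\ge1$ is an integer, we take $Q_0=1$ and $Q_\nu=0$, and the equation with $j=\nu$ determines $k$. If $\nu=0$, we take $k=1$ and $Q_0=0$.

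Let $\|P\|:=\sum|P_j|R^{2j}$, and choose $R$ so that $\eta:=\|U\|$ is small. We have $|4j(j\pm\nu)|\ge2$ whenever this number is nonzero, and $2(2j-\nu)\le4j(j-\nu)$ for integers $j>\nu$. Applied to partial sums, the recursions give
\[
\|P-1\|\le\eta\|P\|,\qquad\|Q-Q_0\|\le\eta\|Q\|+|k|R^{2\nu}\|P-1\|,
\]
and $|k|R^{2\nu}\le\eta\|Q\|$ for $\nu>0$. Hence $\|P-1\|+\|Q-Q_0\|\le C\eta$ and $|k|R^{2\nu}\le1$, uniformly in $\nu$.

For $\nu>0$ we use the basis
\[
y_1=\Big(\frac{r_1}r\Big)^\nu Q+k(r_1r)^\nu P\log\frac r{r_2},\qquad y_2=\Big(\frac r{r_2}\Big)^\nu P .
\]
Its matrix of boundary values is
\[
\begin{pmatrix}
Q(r_1)+kr_2^{2\nu}t^{2\nu-1}(t\log t)P(r_1)& t^\nu P(r_1)\\
t^\nu Q(r_2)&P(r_2)
\end{pmatrix}.
\]
As $r_1=tr_2$ and $2\nu$ is a positive integer, this matrix is holomorphic in $(r_2,\sqrt t,t\log t)$. For small $\eta$ and $\delta_0$ it is uniformly close to the identity on the polydisc. The boundary values of $ry_1'$ and $ry_2'$ are holomorphic in the same variables, and they are bounded by $C(1+\nu)$ by Cauchy's estimates for $P'$ and $Q'$. This proves the claim for $\nu>0$.

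For $\nu=0$ we use $y_1=(Q+P\log(r/r_2))/\log t$ and $y_2=P$. All boundary values are holomorphic in $(r_2,t,1/\log t)$, and the value matrix is close to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Proposition \ref{p:definable}]
\emph{Step 1: decomposition of the sphere.} Let $T_w(\zeta):=(\zeta+w)/(1-\overline w\zeta)$, a rotation of $\Sp$ taking $0$ to $w$. To each inner vertex $I$ we associate the neck
\[
T_{\zeta_I}\big(\{\rho_I/\eps\le|\zeta|\le\eps\rho_{\hat I}\}\big),
\]
whose radii have ratio $t_I$. The rest of $\Sp\setminus a(p,t)$ has one piece for each vertex $J$ which is not a leaf. On that piece we use the coordinate $\zeta\mapsto T_{\zeta_J}(\rho_J\zeta)$. For the children $I$ of $J$, set
\[
M_I(\zeta):=\rho_J^{-1}\,T_{\zeta_J}^{-1}\circ T_{\zeta_I}(\rho_J\zeta).
\]
The piece is then $\{|\zeta|<1/\eps\}$, or the whole sphere if $J=o$, with the following sets removed: the discs $M_I(\{|\zeta|\le\eps\})$ for inner children, and the points $M_I(0)$ for leaves.

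The maps $M_I$ depend analytically on $(p,t)$ in a full neighborhood of $(p^0,0)$, because $T_w^{-1}\circ T_{w+\rho p}(\rho\zeta)$ vanishes at $\rho=0$. Their values $M_I^0$ at $(p^0,0)$ do not depend on $\eps$. They are $T_{p^0_I}$ if $J=o$, and the translations by $p^0_I/(1+|\zeta_J|^2)$ otherwise. We fix $\eps<R/2$ so that the discs $M_I^0(\{|\zeta|\le2\eps\})$ of siblings are disjoint, lie in $\{|\zeta|<1/\eps\}$, and miss all the $K_j$ when $J=o$. The description above is then valid for small $\delta$.

\smallskip
\emph{Step 2: a fixed Hilbert space.} Let $\Omega_J$ be the model piece defined by the maps $M_I^0$. Take cut-off functions $\chi_I$ equal to $1$ near $M^0_I(\{|\zeta|\le\eps\})$ and supported in $M^0_I(\{|\zeta|<2\eps\})$. For small $\delta$,
\[
\Phi_J:=\mathrm{id}+\sum_{\hat I=J}\chi_I\big(M_I\circ(M_I^0)^{-1}-\mathrm{id}\big)
\]
is $C^1$-close to the identity and maps $\Omega_J$ diffeomorphically onto the actual piece. It preserves the angular parameter on each boundary circle, and $\Phi_o$ fixes the discs $K_j$.

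Extended by radial stretching on the necks, these maps identify all the punctured spheres, and hence all the bundles $\I_{a(p,t)}$. The restrictions of sections to the pieces thus form a fixed Hilbert space
\[
\mathcal K:=\bigoplus_JW^{1,2}(\Omega_J;\I\otimes\R^n),
\]
on which $\Pi$ does not depend on the parameters.

For $v\in\mathcal K$, let $\langle\mathsf Bv,v\rangle$ be the minimum of $\F+|\Pi\cdot|^2$ over all extensions of $v$ to the necks. By \eqref{e:coercive}, the symmetric operator $\mathsf B$ is well defined and invertible for every $(p,t)\in\mathcal P$, and
\begin{equation}\label{e:GB}
G(p,t,\xi)=|\xi|^2-\xi\cdot\Pi\mathsf B^{-1}\Pi^*\xi .
\end{equation}
By conformal invariance, \eqref{e:coercive} also gives, with $c_0>0$ independent of $(p,t)$,
\begin{equation}\label{e:Blower}
\langle\mathsf Bv,v\rangle\ge c_0\sum_J\int_{\Omega_J}|\nabla v|^2 .
\end{equation}

\smallskip
\emph{Step 3: analyticity of $\mathsf B$.} Let $\mathbf x:=\big(p,(\sqrt{t_I},\,t_I\log t_I,\,1/\log t_I)_I\big)$ and $\mathbf x^0:=(p^0,0)$. We claim that $\mathsf B$ is the restriction of an analytic operator-valued function of $\mathbf x$, defined near $\mathbf x^0$.

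The pieces contribute integrals over $\Omega_J$ whose coefficients are analytic functions of $(p,t)$ with values in $L^\infty$. A neck contributes $\sum\mathsf N_\nu\hat v_\nu\cdot\hat v_\nu$, with $r_2=\eps\rho_{\hat I}$. Here $\hat v_\nu$ are the Fourier coefficients of the two traces of $v$, and $\nu$ runs over integers or half-integers according to the holonomy. By the trace theorem, $\sum(1+\nu)|\hat v_\nu|^2\le C\|v\|_{\mathcal K}^2$. By Cauchy's estimates, the uniformly bounded family $(F_\nu)$ of Lemma \ref{l:neck} is analytic as a map into $\ell^\infty$. The claim follows.

\smallskip
\emph{Step 4: the inverse.} Let $\mathsf P$ be the orthogonal projection of $\mathcal K$ onto the finite-dimensional space of parallel sections. The bound \eqref{e:Blower} persists at $\mathbf x^0$, so $\mathsf B(\mathbf x^0)+\mathsf P$ is coercive by the Poincar\'e inequality. Hence $\mathsf R:=(\mathsf B+\mathsf P)^{-1}$ is analytic near $\mathbf x^0$.

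For $(p,t)\in\mathcal P$ the operator $1-\mathsf{RP}=\mathsf{RB}$ is invertible. Therefore so is $1-\mathsf{PRP}$ on the range of $\mathsf P$, and
\[
\mathsf B^{-1}=\mathsf R+\mathsf{RP}\,(1-\mathsf{PRP})^{-1}\,\mathsf{PR}.
\]
By Cramer's rule, the entries of $\Pi\mathsf B^{-1}\Pi^*$ are quotients of functions of $\mathbf x$ which are analytic near $\mathbf x^0$, with a denominator that does not vanish on $\mathcal P$. Since $(p,t)\mapsto\mathbf x$ is analytic and definable on $\mathcal P$, the conclusion follows from \eqref{e:GB}.
\end{proof}

\section{The \L ojasiewicz inequality on the sphere}\label{s:loj}
In this section we transfer Theorem \ref{t:kurdyka} from $G$ to $\F$. We say that $v\in\HH_a$ is \emph{$\sigma$-critical} if, for all $\phi\in\HH_a$ and all smooth vector fields $X$,
\[
\Big|\int_\Sp\big(\nabla v\cdot\nabla\phi-\lambda v\cdot\phi\big)\Big|\le\sigma\|\phi\|_2
\quad\text{and}\quad
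|\delta_X\F(v)|\le2\sigma\|X\|_\infty\|\nabla v\|_2 .
\]

\begin{proposition}\label{p:loj}
Given $\alpha$, $m$ and $n$, there is an admissible modulus $\omega_0$ such that
\[
\omega_0(|\F(v)|)\le\sigma
\]
for every $\sigma$-critical $v\in\HH_a$ with $\#a\le m$ and $\|v\|_2\le2$.
\end{proposition}

\subsection{The gradient of the reduced functional}
We replace $t_I$ by the bounded variable $\ell_I:=-1/\log t_I$.

\begin{lemma}\label{l:gradient}
Fix $\mathcal T$ and $p^0$, and let $\delta$ be small. Let $(p,t)\in\mathcal P$, and let $v\in\HH_{a(p,t)}$ be $\sigma$-critical, with $\|v\|_2\le2$ and $0<\sigma\le1$. Then, at the point $(p,t,\xi)$ with $\xi:=\Pi v$,
\[
|\F(v)-G|\le2\sigma^2\quad\text{and}\quad|\nabla_{(p,\ell,\xi)}G|\le C\sigma,
\]
where $C$ does not depend on $(p,t)$, $v$ or $\sigma$.
\end{lemma}
\begin{proof}
\emph{Step 1: the variable $\xi$.} We have $-\Delta v-\lambda v=f$ with $\|f\|_2\le\sigma$. Hence $|\F(v)|\le2\sigma$ and $\|v\|_{W^{1,2}}\le C$. Let $q$ be the minimizer in \eqref{e:G}, and set $w:=v-q$. Subtracting the equations for $v$ and $q$, we get
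\[
\int_\Sp\big(\nabla w\cdot\nabla\phi-\lambda w\cdot\phi\big)+\Pi w\cdot\Pi\phi=\int_\Sp f\cdot\phi\quad\text{for all }\phi\in\HH_{a(p,t)}.
\]
By \eqref{e:coercive} and \eqref{e:sup},
\begin{equation}\label{e:w}
\|w\|_{W^{1,2}}\le2\sigma,\qquad\|\Delta w\|_2+\|w\|_\infty\le C\sigma,\qquad\|\Delta v\|_2+\|v\|_\infty\le C.
\end{equation}
Thus $\F(v)-G=\F(w)+|\Pi w|^2\in[0,2\sigma^2]$ and $|\nabla_\xi G|=2|\Pi w|\le C\sigma$.

\smallskip
\emph{Step 2: moving the branch points.} Let $X$ vanish on the discs $K_j$, and suppose that its flow moves $a(p,t)$ along a smooth curve of parameters. The section $q\circ\Psi_\tau^{-1}$ competes in \eqref{e:G}, has the same image under $\Pi$ as $q$, and is optimal at $\tau=0$. Since $G$ is differentiable, its derivative along the curve is $\delta_X\F(q)$.

Suppose also that $X$ is supported in a fixed bounded subset of $\C$, that $|\nabla X|\le C$, and that $X$ is holomorphic outside an annulus $A$. We compare $\delta_X\F(q)$ with $\delta_X\F(v)$ using \eqref{e:inner} and \eqref{e:w}, and obtain
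\begin{equation}\label{e:dG}
|\delta_X\F(q)|\le C\sigma\|X\|_\infty+C\|\nabla w\|_{L^2(A)}\big(\|\nabla v\|_{L^2(A)}+\|\nabla w\|_{L^2(A)}\big).
\end{equation}

Fix $I\ne o$ and write $\rho:=\rho_{\hat I}$. If $I$ is inner, the leaves below $I$ lie within distance $Ct_I\rho$ of $\zeta_I$. All leaves which are neither below $I$ nor equal to it, and all the discs $K_j$, lie at distance at least $c_1\rho$ from $\zeta_I$, for some $c_1>0$.

Let $\chi_s$ be a standard cut-off function, equal to $1$ on $\{|\zeta-\zeta_I|\le s\}$ and to $0$ outside $\{|\zeta-\zeta_I|<2s\}$. For a unit vector $e\in\C$, the flow of $X=\chi_{c_1\rho/4}\,\rho e$ replaces $p_I$ by $p_I+\tau e$ for small $\tau$. So \eqref{e:dG} gives $|\nabla_{p_I}G|\le C\sigma$.

\smallskip
\emph{Step 3: the variables $\ell_I$.} Let $I$ be inner and $t:=t_I$. Let $\eta$ be the logarithmic cut-off equal to $1$ for $|\zeta-\zeta_I|\le t^{1/2}\rho$ and to $0$ for $|\zeta-\zeta_I|\ge t^{1/4}\rho$. Testing with $\eta^2w$ and using \eqref{e:w}, we find
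\[
\int_\Sp\eta^2|\nabla w|^2\le4\|w\|_\infty^2\|\nabla\eta\|_2^2+2\|w\|_\infty\|\Delta w\|_2\|\eta\|_2\le\frac{C\sigma^2}{|\log t|}.
\]
In the same way, $\int_\Sp\eta^2|\nabla v|^2\le C/|\log t|$. Between the radii $t^{3/4}\rho$ and $t^{1/2}\rho$ there are at least $|\log t|/C$ disjoint annuli $A=\{s<|\zeta-\zeta_I|<2s\}$. One of them satisfies
\[
\int_A\big(|\nabla v|^2+\sigma^{-2}|\nabla w|^2\big)\le\frac C{|\log t|^2}.
\]
The flow of $X=\chi_s\,(\zeta-\zeta_I)$ replaces $t_I$ by $e^\tau t_I$ for small $\tau$, and $\|X\|_\infty\le Ct^{1/2}$. By \eqref{e:dG}, $|t\,\partial_{t_I}G|\le C\sigma|\log t|^{-2}$, that is, $|\partial_{\ell_I}G|\le C\sigma$.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Proposition \ref{p:loj}]
We may assume that $0<\sigma\le1$. After a rotation, we may also assume that $a$ lies in a compact subset of $\C$ depending only on $m$.

We claim that finitely many sets $a(\mathcal P)$, each satisfying Proposition \ref{p:definable} and Lemma \ref{l:gradient}, contain all these configurations. Given a sequence of configurations, pass to a subsequence and group the points according to their limits. For each group $I$ with at least two points, let $\zeta_I$ be one of them and let $\rho_I$ be its diameter. Translate by $-\zeta_I$, divide by $\rho_I$, and repeat. The result is a tree whose inner vertices have at least two children. Moreover, the parameters $p$ converge to a base point, and the ratios $\rho_I/\rho_{\hat I}$ tend to zero.

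There are finitely many such trees. For each of them, countably many of the sets $\{|p_I-p^0_I|<\delta\}$ cover all base points. So there is a countable family $a(\mathcal P_1),a(\mathcal P_2),\dots$ such that every sequence of configurations has a subsequence in one member. If no finite subfamily were a cover, a sequence $a_k\notin\bigcup_{i\le k}a(\mathcal P_i)$ would contradict this. The claim follows.

It now suffices to consider one set $\mathcal P$. We apply Theorem \ref{t:kurdyka} to $G$ in the variables $(p,\ell,\xi)$, with $|\xi|<3\sqrt{\lambda+1}$. By Lemma \ref{l:gradient}, $|G|\le4\sigma$. Hence one of the following holds:
\begin{itemize}
\item $\sigma\ge s_0/4$;
\item $|\F(v)|\le4\sigma^2$;
\item $0<|\F(v)|/2\le|G|<s_0$, and so $\omega(|\F(v)|/2)\le C\sigma$.
\end{itemize}
We can therefore take $\omega_0(s):=\min\{s_0/4,\ \sqrt s/2,\ \omega(s/2)/C\}$.
\end{proof}

\section{The epiperimetric inequality}\label{s:epi}
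In this section we build the competitor from a descent curve of $\F$ in $\V_m$.

\begin{proof}[Proof of Theorem \ref{t:epi}]
Set $e:=(2\alpha+1)E$, so that $\F(c)\le e$ by \eqref{e:slicing}. Set $\mu:=\omega_0(e/2)$, and note that $\mu\le1$ and $\mu^2\le e/2$.

\smallskip
\emph{Step 1: the discrete flow.} Fix a small $\tau>0$, and start from $v_0:=c$ and $l_0:=0$. As long as $\F(v_k)>e/2$ and $l_k<1/2$, let $v_{k+1}$ minimize
\[
\F(v)+\tau^{-1}\dd_2(v,v_k)^2\quad\text{over }\V_m,
\]
and set $d_k:=\dd_2(v_{k+1},v_k)$ and $l_{k+1}:=l_k+d_k$. Since $\|v_k\|_2\le1+l_k\le\frac32$, we have $\F(v)\ge\|\nabla v\|_2^2-2\lambda\dd_2(v,v_k)^2-C$. Hence the minimizer exists by Lemma \ref{l:closed}, and $d_k\le C\sqrt\tau$. In particular $\|v_{k+1}\|_2\le2$.

By minimality and the triangle inequality,
\[
\F(v_{k+1})\le\F(v)+\frac{2d_k}\tau\,\dd_2(v,v_{k+1})+\frac1\tau\,\dd_2(v,v_{k+1})^2\quad\text{for all }v\in\V_m.
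\]
Outer and inner variations of $v_{k+1}$ stay in $\V_m$, so $v_{k+1}$ is $(d_k/\tau)$-critical. If $\F(v_{k+1})>e/2$, Proposition \ref{p:loj} gives $d_k\ge\tau\mu$, and thus
\[
\F(v_{k+1})\le\F(v_k)-d_k^2/\tau\le\F(v_k)-\mu d_k .
\]
The scheme therefore stops after finitely many steps, and $\F(v_k)\le\max\{e-\mu l_k,e/2\}$ for all $k$.

\smallskip
\emph{Step 2: the descent curve.} Set $\Gamma_\tau(0):=c$ and $\Gamma_\tau(l):=v_k$ for $l_{k-1}<l\le l_k$, and keep $\Gamma_\tau$ constant after the last step. These curves are bounded in $W^{1,2}$ and satisfy $\dd_2(\Gamma_\tau(l),\Gamma_\tau(l'))\le|l-l'|+C\sqrt\tau$. By Lemma \ref{l:closed} and a diagonal argument, as $\tau\to0$ they subconverge to a $1$-Lipschitz curve $\Gamma:[0,\frac12]\to(\V_m,\dd_2)$ with
\[
\Gamma(0)=c\quad\text{and}\quad\F(\Gamma(l))\le\max\{e-\mu l,\ e/2\}.
\]

\smallskip
\emph{Step 3: the competitor.} For $\kappa\in(0,\frac12]$, set $\phi_r:=\Gamma(\kappa\mu(1-r))$ and $h(r\theta):=r^\alpha\phi_r(\theta)$. The curve $r\mapsto\iota\circ\phi_r$ is bounded in $W^{1,2}(\Sp)$ and Lipschitz in $L^2(\Sp)$. Hence $h\in W^{1,2}(B_1;\X)$, its trace is $c$, and $\|\partial_r\phi_r\|_2\le C\kappa\mu$. Moreover $\F(\phi_r)\le e-\kappa\mu^2(1-r)$. By \eqref{e:slicing},
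\[
W(h)\le E-\frac{\kappa\mu^2}{(2\alpha+1)(2\alpha+2)}+C\kappa^2\mu^2 .
\]
We conclude by choosing $\kappa$ small.
\end{proof}

\section{Covering the zeros of a trace}\label{s:cover}
This section contains the indirect part of the argument.

\begin{proposition}\label{p:cover}
Let $u_k$ be $\eta_k$-minimizers in $B_2$, with $\eta_k\to0$, which converge locally uniformly to a homogeneous minimizer $b\not\equiv0$. Suppose that, for a bounded sequence $\alpha_k$ and some $\D_k>0$,
\begin{equation}\label{e:shell}
\int_{B_{1+s}\setminus B_{1-s}}|x\cdot\nabla u_k-\alpha_ku_k|^2\le\D_k\,s\quad\text{for all }s\in(0,\tfrac12).
\end{equation}
Then there is $m$ such that, along a subsequence, $Z_k:=\{u_k=0\}\cap\Sp$ is covered by at most $m$ balls $B_s(x)$, each satisfying
\begin{equation}\label{e:good}
x\in\Sp,\qquad s\le\tfrac18,\qquad\sup_{B_{2s}(x)}|u_k|^2\le m\D_k .
\end{equation}
\end{proposition}
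\begin{proof}
Call a sequence of sets $E_k\subset Z_k$ \emph{coverable} if the conclusion holds with $E_k$ in place of $Z_k$. A \emph{window} is a sequence $(x_k,s_k)\in\Sp\times(0,\frac14]$ such that suitable multiples of $u_k(x_k+s_k\,\cdot)$ converge uniformly in $B_3$ to a minimizer $w\not\equiv0$. Its \emph{order} is the order of $w$ at $0$. We prove the following by induction on $j\in\N_0$.

\smallskip
\emph{Claim. If a window has order at most $j/2$, and $\sup_{y\in E_k}|y-x_k|=o(s_k)$, then $(E_k)$ is coverable.}
\smallskip

The hypotheses pass to subsequences, so the claim can be applied to finitely many windows in turn. It implies the proposition, because $Z_k$ accumulates only at the finitely many zeros $x$ of $b$ on $\Sp$, and each $(x,\frac14)$ is a window.

If $j=0$, then $w(0)\ne0$ and $E_k$ is eventually empty. Let $j\ge1$. A single zero is covered by one small ball, by continuity and since $\D_k>0$. We may thus assume that $d_k:=8\operatorname{diam}E_k>0$. Set
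\[
\nu:=\tfrac j2+\tfrac14,\qquad h_k(s):=\fint_{B_s(x_k)}|u_k|^2 .
\]
After multiplying $s_k$ by a small constant, we may assume that the ratio \eqref{e:doubling} for $w$ is less than $4^\nu$ on $(0,1]$. We may also move $x_k$ to a point of $E_k$, which does not change $w$. Let $t_k$ be the least $t\in[d_k,s_k]$ such that
\begin{equation}\label{e:hk}
h_k(2s)\le4^\nu h_k(s)\quad\text{for all }s\in[t,s_k].
\end{equation}
By the convergence to $w$, we have $t_k=o(s_k)$. Moreover, either $t_k=d_k$ or equality holds in \eqref{e:hk} at $s=t_k$. Up to a subsequence, there are two cases.

\smallskip
\emph{Case 1: $h_k(t_k)/\D_k$ is bounded.} The ball $B_{t_k/4}(x_k)$ contains $E_k$, and it satisfies \eqref{e:good} for some $m$, by Lemma \ref{l:compact}.

\smallskip
\emph{Case 2: $h_k(t_k)/\D_k\to\infty$.} Set $w_k(y):=h_k(t_k)^{-1/2}u_k(x_k+t_ky)$. By \eqref{e:hk} and Lemma \ref{l:compact}, a subsequence converges locally uniformly to a global minimizer $w'\not\equiv0$ with $N_{w'}(\infty)\le\nu$. We may assume that $x_k\to e\in\Sp$. By \eqref{e:shell}, for each $R$ and large $k$,
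\[
\int_{B_R}\big|(x_k+t_ky)\cdot\nabla w_k-\alpha_kt_kw_k\big|^2\,dy\le\frac{R\,\D_k}{h_k(t_k)}\to0 .
\]
Since $w_k$ is locally bounded in $W^{1,2}$ and $t_k\to0$, the limit $w'$ is invariant in the direction $e$.

Lemma \ref{l:planar} now gives $N_{w'}(\infty)\le j/2$. By \eqref{e:doubling}, the inequality \eqref{e:hk} is strict at $s=t_k$ for large $k$, and so $t_k=d_k$. The sets $(E_k-x_k)/t_k$ then contain $0$ and have diameter $\frac18$. They subconverge, in the Hausdorff sense, to a set of zeros of $w'$ in $e^\perp$ with at least two points.

By Lemma \ref{l:planar}, this set is finite and each of its points has order at most $(j-1)/2$. Accordingly, $E_k$ splits into finitely many parts, each of which satisfies the hypothesis of the claim for $j-1$ in a window of scale $t_k$. This closes the induction.
\end{proof}

\section{Proof of the main results}\label{s:final}
We now combine Theorem \ref{t:epi} with Proposition \ref{p:cover} at every scale.

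\begin{proof}[Proof of Theorem \ref{t:main}]
Write $H(r):=H_u(0,r)$ and $N(r):=N_u(0,r)$. Where $H(r)>0$, set $u_r:=H(r)^{-1/2}u(r\,\cdot)$ and let $c_r$ be its trace, so that $\|c_r\|_2=1$. Constants may depend on $u$, but not on the scale.

\smallskip
\emph{Step 1: monotonicity.} By Condition \ref{cond} and the Poincar\'e inequality,
\begin{equation}\label{e:almost}
N(r)\le\int_{B_1}|\nabla h|^2+Cr\,(1+N(r))\quad\text{whenever }h=c_r\text{ on }\Sp.
\end{equation}
A direct differentiation gives, for almost every such $r$,
\[
rN'=\mathcal A+\int_\Sp|x\cdot\nabla u_r-Nu_r|^2,\quad\text{where}\quad\mathcal A(r):=\|\nabla c_r\|_2^2-N(N+1).
\]
The $N(r)$-homogeneous extension of $c_r$ has energy $N+\mathcal A/(2N+1)$, so \eqref{e:almost} yields $\mathcal A\ge-Cr(1+N)^2$.

By (ii) of Condition \ref{cond}, $u$ does not vanish identically near $0$. So $1/(1+N)=H/(H+r^{-1}\int_{B_r}|\nabla u|^2)$ is locally absolutely continuous, and we have shown that its derivative is at most $C$. It has a limit at $0$, which is positive by (ii). Thus $H>0$ for small $r$, and $N(r)\to\alpha<\infty$.

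For a large constant $C_1$, the function $\Theta(r):=N(r)-\alpha+C_1r$ satisfies, for small $r$,
\[
r\Theta'\ge|\mathcal A|+\int_\Sp|x\cdot\nabla u_r-Nu_r|^2+r .
\]
In particular, it is positive and increasing, and $\Theta(0^+)=0$. For small $\rho$ set
\[
\D:=\Theta(8\rho)-\Theta(\rho)+\Theta(\rho)^2,\qquad
\mathcal R(r):=\int_\Sp|x\cdot\nabla u_r-\alpha u_r|^2 .
\]
Then $\rho\le\D$, and $\D\to0$ as $\rho\to0$. On $[\rho,8\rho]$ we have $|N-\alpha-\Theta(\rho)|\le C\D$ and $(N-\alpha)^2\le C\D$. Therefore
\begin{equation}\label{e:dissipation}
\int_\rho^{8\rho}\big(|\mathcal A|+\mathcal R\big)\frac{dr}r\le C\D .
\end{equation}
Differentiating $H$, we also get
\begin{equation}\label{e:H}
\big|r\,\partial_r\log(r^{-2\alpha}H)\big|\le2\sqrt{\mathcal R}.
\end{equation}
Hence the values of $H$ on $[\rho,8\rho]$ are comparable. By Lemma \ref{l:compact} and \eqref{e:dissipation}, every sequence $u_{r_k}$ with $r_k\to0$ subconverges locally uniformly to a nonzero $\alpha$-homogeneous minimizer. The limit vanishes at $0$, so $\alpha>0$.

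\smallskip
\emph{Step 2: a trace in $\V_m$.} By \eqref{e:dissipation} and the weak maximal inequality, there is $r\in(2\rho,4\rho)$ such that $c:=c_r\in W^{1,2}$, $|\mathcal A(r)|\le C\D$, and $u_r$ satisfies \eqref{e:shell} with constant $C\D$. For this radius,
\[
\F(c)=\mathcal A+(2\alpha+1)(N-\alpha)+(N-\alpha)^2\le(2\alpha+1)\Theta(\rho)+C\D .
\]

There is $m$ such that, for all small $\rho$, the zeros of $c$ are covered by at most $m$ balls $B_{s_i}(x_i)$ with $x_i\in\Sp$, $s_i\le\frac18$ and $|c|^2\le m\D$ on $B_{2s_i}(x_i)\cap\Sp$. Indeed, otherwise the value $m=k$ would fail for some $\rho_k\to0$, against Proposition \ref{p:cover}.

Let $\chi_i:\Sp\to[0,1]$ be standard cut-off functions, vanishing near $\overline B_{s_i}(x_i)$ and equal to $1$ outside $B_{2s_i}(x_i)$. Set $\chi:=\prod_i\chi_i$. Since $\|\Delta\chi_i\|_1+\|\nabla\chi_i\|_2\le C$, we have $\|\Delta\chi\|_1\le Cm^2$. For $\tau\in[0,1]$ put $\chi^\tau:=1-\tau(1-\chi)$. Integrating by parts,
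\[
\int_\Sp|\nabla(\chi^\tau c)|^2=\int_\Sp\Big((\chi^\tau)^2|\nabla c|^2-\chi^\tau\Delta\chi^\tau\,|c|^2\Big)\le\int_\Sp|\nabla c|^2+C\D .
\]
Also $\int_{\{\chi<1\}}|c|^2\le C\D$. Hence, with $E:=\Theta(\rho)+C_2\D$ and $C_2$ large,
\begin{equation}\label{e:path}
\F(\chi^\tau c)\le(2\alpha+1)E\quad\text{for all }\tau\in[0,1].
\end{equation}

We check that $\chi c\in\V_m$. Let $K:=\Sp\cap\bigcup_i\overline B_{s_i}(x_i)$. On $\Sp\setminus K$ the map $c$ is continuous and nonzero, so it comes from a section of $\I\otimes\R^n$ for a flat line bundle $\I$. The set $a':=\{x_i\}$ meets every component of $K$. By Alexander duality, the restriction $H^1(\Sp\setminus a';\mathbb Z/2)\to H^1(\Sp\setminus K;\mathbb Z/2)$ is onto. Thus $\I$ is the restriction of $\I_a$ for some $a\subset a'$. Since $\chi$ vanishes near $K$, the map $\chi c$ comes from an element of $\HH_a$.

\smallskip
\emph{Step 3: comparison.} Let $\tilde h$ be the competitor of Theorem \ref{t:epi} for the trace $\chi c$ and the number $E$. Define
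\[
h(x):=\begin{cases}
|x|^\alpha\,\big(\chi^{2-2|x|}c\big)(x/|x|)&\text{if }\frac12\le|x|\le1,\\
2^{-\alpha}\,\tilde h(2x)&\text{if }|x|<\frac12,
\end{cases}
\]
where the superscript on $\chi$ is the parameter $\tau$ of Step 2. By \eqref{e:slicing} and \eqref{e:path},
\[
W(h)\le(1-2^{-2\alpha-1})E+C\D+2^{-2\alpha-1}W(\tilde h)\le\Theta(\rho)+C\D-2^{-2\alpha-1}\omega(\Theta(\rho))^2 .
\]
On the other hand, \eqref{e:almost} gives $W(h)\ge N(r)-\alpha-Cr\ge\Theta(\rho)-C\D$. Thus $\omega(\Theta(\rho))^2\le C\D$. By \eqref{e:small}, the term $\Theta(\rho)^2$ in $\D$ can be absorbed, and we arrive at
\begin{equation}\label{e:key}
\omega(\Theta(\rho))^2+\D\le C\big(\Theta(8\rho)-\Theta(\rho)\big)\quad\text{for all small }\rho.
\end{equation}

\smallskip
\emph{Step 4: summation.} Set $\Theta_k:=\Theta(8^{-k})$ and $e_k:=\Theta_k-\Theta_{k+1}$, and let $k$ be large. Either $e_k\ge\Theta_k/2$, or $\Theta_{k+1}\ge\Theta_k/2$ and then $Ce_k\ge\omega(\Theta_k/2)^2$ by \eqref{e:key}. So $\sqrt{e_k}\ge\tilde\omega(\Theta_k)$ for an admissible modulus $\tilde\omega$, and
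\[
\sqrt{e_k}\le\frac{e_k}{\tilde\omega(\Theta_k)}\le\int_{\Theta_{k+1}}^{\Theta_k}\frac{ds}{\tilde\omega(s)} .
\]
Hence $\sum_k\sqrt{e_k}<\infty$. By \eqref{e:dissipation}, \eqref{e:key} and the Cauchy--Schwarz inequality, $\sqrt{\mathcal R(r)}/r$ is integrable near $0$.

By \eqref{e:H}, $r^{-2\alpha}H(r)$ then has a finite and positive limit. The traces of $r^{-\alpha}u(r\,\cdot)$ form a curve in $L^2(\Sp;\X)$ of speed at most $(r^{-2\alpha}H\,\mathcal R)^{1/2}/r$, so they converge as $r\to0$. All the homogeneous limits found in Step 1 therefore coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dir}]
After a translation and a dilation, $u$ satisfies Condition \ref{cond} with $\Lambda=0$, by (M2). So Theorem \ref{t:main} applies.
\end{proof}

For spinors we use a calibration argument, similar to the one which shows that complex varieties are Dirichlet minimizing \cite{Alm,Spa}.

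\begin{proof}[Proof of Theorem \ref{t:spinor}]
Let $u$ be the $\X$-valued map representing $\psi$ near $p$. After scaling the metric, we may assume that it is defined near $\overline B_1$. The truncations $(1-\eps/|u|)_+u$ are Lipschitz with bounded energy, so $u\in W^{1,2}(B_1;\X)$.

Let $\gamma_1,\gamma_2,\gamma_3$ be the skew-symmetric Clifford matrices at $p$, and set $D_0:=\sum_i\gamma_i\partial_i$. The equation $D\psi=0$ gives
\begin{equation}\label{e:D0}
|D_0u|\le C\big(|x||\nabla u|+|u|\big)\quad\text{almost everywhere.}
\end{equation}
We claim that every $h\in W^{1,2}(B_1;\X)$ satisfies, in the sense of distributions,
\begin{equation}\label{e:null}
|D_0h|^2-|\nabla h|^2=\sum_{i\ne j}\partial_i\langle\gamma_ih,\gamma_j\partial_jh\rangle .
\end{equation}
For single-valued $h$ this follows from $\gamma_i\gamma_j+\gamma_j\gamma_i=-2\delta_{ij}$. If $h$ is Lipschitz, then $(1-\eps/|h|)_+h$ has a single-valued lift near every point, and we let $\eps\to0$. For general $h$, apply the Lipschitz truncation to $\iota\circ h$ and compose with $\varpi$. This gives maps $h_k$ with $|h_k|+|\nabla h_k|\le Ck$ and $k^2|\{h_k\ne h\}|\to0$, so all the quadratic expressions in \eqref{e:null} converge in $L^1$.

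Let $h=u$ outside a ball $B\Subset B_1$. We test \eqref{e:null}, for $u$ and for $h$, with a cut-off function equal to $1$ on $B$, and subtract. We obtain
\[
\int_B|\nabla u|^2-\int_B|\nabla h|^2=\int_B|D_0u|^2-\int_B|D_0h|^2\le\int_B|D_0u|^2 .
\]
With \eqref{e:D0}, this is (i) of Condition \ref{cond}.

Taubes proved that $\int_{\partial B_r(p)}|\psi|^2>0$ for small $r$, and that $r\int_{B_r(p)}|\nabla\psi|^2\big/\int_{\partial B_r(p)}|\psi|^2$ has a finite limit as $r\to0$ (\cite{T2}; see also \cite{Zha}). Covariant and ordinary derivatives differ by $O(|u|)$, so this and the Poincar\'e inequality give (ii).

Theorem \ref{t:main} now provides $\alpha$ and $b$. Rescaling \eqref{e:D0} shows that $D_0b=0$ on $\{b\ne0\}$, so $b$ is a $\mathbb Z/2$ harmonic spinor on $\R^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:zero}]
The first two assertions follow from Lemma \ref{l:planar} and the uniform convergence on $\Sp$. Suppose that $b$ changes sign along a small circle in $\Sp$ around one of its zeros. By uniform convergence, so does the rescaled solution for all small $r$. It must then vanish in the disc bounded by that circle.
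\end{proof}

\begin{proof}[Proof of Theorem \ref{t:discrete}]
Let $b_k$ be homogeneous minimizers of degrees $\alpha_k\to\alpha$, with $\alpha_k\ne\alpha$, whose traces $c_k$ have unit $L^2$ norm. By (M1), $\alpha>0$. By Lemma \ref{l:compact}, we may assume that $b_k$ converges locally uniformly to a nonzero homogeneous minimizer.

The hypothesis \eqref{e:shell} holds for any $\D_k>0$. Since $c_k$ has finitely many zeros, we can choose $\D_k$ so small that $\sup_B|b_k|^2\ge k\D_k$ for every ball $B$ which is centered on $\Sp$ and contains two of them. Proposition \ref{p:cover} then shows that, along a subsequence, $c_k$ has at most $m$ zeros, with $m$ independent of $k$. In particular $c_k\in\V_m$.

Set $\lambda_k:=\alpha_k(\alpha_k+1)$. As $b_k$ is harmonic off its zeros, $-\Delta c_k=\lambda_kc_k$. Next, use \eqref{e:slicing} with exponent $\alpha_k$ and $\phi_r=c_k\circ\Psi^{-1}_{\tau\chi(r)}$, where $0\le\chi\in C_c^\infty(0,1)$. By the minimality of $b_k$, all inner variations of $\int_\Sp(|\nabla v|^2-\lambda_k|v|^2)$ vanish at $c_k$.

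Hence $c_k$ is $|\lambda_k-\lambda|$-critical for $\F$, and $\F(c_k)=\lambda_k-\lambda$. Proposition \ref{p:loj} gives $\omega_0(|\lambda_k-\lambda|)\le|\lambda_k-\lambda|$, which contradicts \eqref{e:small} for large $k$.
\end{proof}

\end{document}
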